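\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\detz}{\operatorname{det}_\zeta}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title[Finite-size corrections for gradient fields]{Universal finite-size corrections for gradient fields:\\ screen the long waves instead of cutting the lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the logarithm of the partition function of the Ginzburg--Landau (or $\nabla\phi$) interface model up to an error that tends to zero. The potential is uniformly convex with H\"older continuous Hessian, and need not be close to a quadratic one. On a torus, in any dimension $d\ge2$ and at any tilt, the correction to the bulk free energy is given by the zeta-regularized determinant of the homogenized operator.

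\smallskip

For $d=2$ this correction is the partition function of the free boson, as predicted by conformal field theory. In particular, the central charge read off from the free energy equals one. On a rectangle with zero boundary values we obtain the logarithmic corner term of Cardy and Peschel and the universal dependence on the aspect ratio.

\smallskip

The proof adapts the method by which Clozeau, Josien, Otto and Xu computed the bias of periodic approximations in stochastic homogenization. We differentiate along a family of periodized Gaussian ensembles, and homogenize the Green function that appears in the derivative.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the main result}

\subsection{Gradient fields}
Let $d\ge2$. For a vector $\bL=(L_1,\dots,L_d)$ of positive integers we write
\[
\T:=\prod_{i=1}^d\Z/L_i\Z,\qquad N:=\prod_{i=1}^dL_i,\qquad L:=\min_iL_i .
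\]
The lattice gradient of $\phi\colon\T\to\R$ is $\nabla_i\phi(x):=\phi(x+e_i)-\phi(x)$, and $\nabla^*$ is its adjoint. Given a potential $V\colon\R^d\to\R$ and a tilt $u\in\R^d$, the partition function of the gradient field is
\begin{equation}\label{Z}
Z(\bL,u):=\int\exp\Big(-\sum_{x\in\T}V(u+\nabla\phi(x))\Big)\prod_{x\ne0}d\phi(x),\qquad\phi(0)=0 .
\end{equation}
We call $V$ \emph{classical} if $V(z)=\sum_iv(z_i)$ with an even function $v$. An example is $v(t)=\frac12t^2-\mu\cos t$ with $|\mu|<1$, which arises from the lattice dipole gas. The free energy per site,
\begin{equation}\label{sigma}
\sigma(u):=-\lim_{L\uparrow\infty}L^{-d}\log Z\big((L,\dots,L),u\big),
\end{equation}
is known as the surface tension.

\subsection{The prediction of finite-size scaling}
Gradient fields are critical: their correlations decay algebraically. For a critical system on a torus, finite-size scaling predicts that $\log Z+N\sigma$ depends on the microscopic model only through its scaling limit \cite{PF}. For $d=2$, conformal field theory makes this explicit in terms of the central charge ${\sf c}$.
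\begin{itemize}
\item On a long cylinder of circumference $L$, the free energy per site of an isotropic model should be $\sigma-\pi{\sf c}/(6L^2)$ to leading order \cite{BCN,Af}.
\item On a torus of modulus $\tau$, a free boson (${\sf c}=1$) contributes a factor proportional to $({\rm Im}\,\tau)^{-1/2}|\eta(\tau)|^{-2}$, where $\eta$ is Dedekind's function \cite[Chapter 10]{DMS}.
\item On a rectangle, the corners should contribute $\frac{\sf c}4\log L$ to $\log Z$ \cite{CP}, and the aspect ratio should enter through $\eta(iL_2/L_1)^{-{\sf c}/2}$ \cite{KV}.
\end{itemize}
We prove these three predictions for uniformly convex gradient fields, together with their analogues for $d>2$.

\subsection{Earlier results}
Such formulas are theorems for exactly solvable models, among them the planar Ising model \cite{FF}, the discrete Laplacian \cite{DD,Ke,CJK} and dimers \cite{KSW}. Giuliani and Mastropietro \cite{GM} proved the cylinder formula, with ${\sf c}=\frac12$, for weak non-solvable perturbations of the Ising model. We are not aware of an earlier proof for a critical lattice model that is neither solvable nor a small perturbation of a solvable one.

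\medskip

For classical convex potentials, the limit (\ref{sigma}) was constructed by Funaki and Spohn \cite{FS}. The scaling limit of the field is a Gaussian free field \cite{NS,GOS,Mi}. Armstrong and Wu \cite{AW} showed that $\sigma$ is twice differentiable and that its Hessian is the matrix governing this limit. Rates of convergence for the free energy per site, or for its derivatives in $u$, were obtained in \cite{Da,AW,AD}. As far as we know, none of the available bounds is smaller than the surface order $L^{-1}$, whereas the prediction concerns the order $L^{-d}$. The central limit theorem does not close this gap by itself. It describes finitely many long waves, while $\log Z$ is a sum over all $N$ degrees of freedom.

\medskip

A gap of the same kind was closed for linear equations with random coefficients by Clozeau, Josien, Otto and Xu \cite{CJOX}. They show that the bias of the periodic approximation to the homogenized coefficient is of order $L^{-d}$, provided the Gaussian ensemble itself is periodized. To do so they differentiate with respect to the covariance by Price's formula. The derivative involves the Green function at distances of order $L$, where it can be homogenized. This scheme is the starting point of the present paper.

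\subsection{Assumption and main result}

\begin{assumption}\label{A}
The potential $V$ belongs to $C^2(\R^d)$, and there are $\lambda,\gamma\in(0,1]$ such that for all $z,z'\in\R^d$
\[
\lambda\,{\rm id}\le D^2V(z)\le\lambda^{-1}{\rm id},\qquad|D^2V(z)-D^2V(z')|\le\lambda^{-1}|z-z'|^\gamma .
\]
\end{assumption}

For a positive definite matrix $A$, let $\detz(A,\bL)$ be the regularized determinant of $-\nabla\cdot A\nabla$ on the continuum torus $\prod_i\R/L_i\Z$. That is, $\log\detz(A,\bL):=-\zeta'(0)$, where $\zeta$ is the analytic continuation of
\[
\zeta(s)=\sum_{q\in\Lambda^*\setminus\{0\}}(q\cdot Aq)^{-s},\qquad\Lambda^*:=\prod_i\tfrac{2\pi}{L_i}\Z .
\]

\begin{theorem}\label{T1}
Let $d\ge2$ and let $V$ satisfy Assumption \ref{A}. Then the limit (\ref{sigma}) exists and $\sigma\in C^2(\R^d)$. There are $\theta>0$ and $C<\infty$, depending only on $d,\lambda,\gamma$, such that for all $u\in\R^d$ and all $\bL$ with $L\ge C$
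\begin{equation}\label{main}
\Big|\log Z(\bL,u)+N\sigma(u)+\frac12\log\frac{2\pi\detz(D^2\sigma(u),\bL)}{N}\Big|\le C\,N\,L^{-d-\theta}.
\end{equation}
\end{theorem}

The new statement is (\ref{main}); for classical $V$ the assertions on $\sigma$ are contained in \cite{FS,AW}. If the aspect ratios are bounded, the right-hand side is $O(L^{-\theta})$. Since $\zeta(0)=-1$, the exact rate in (\ref{sigma}) is
\[
-L^{-d}\log Z-\sigma=L^{-d}\Big(\big(1-\tfrac d2\big)\log L+\tfrac12\log\big(2\pi\detz(D^2\sigma,(1,\dots,1))\big)+O(L^{-\theta})\Big).
\]
The estimate is uniform in the aspect ratios, so it also covers cylinders and slabs. Our exponent $\theta$ is small and presumably not optimal, and the proof uses convexity throughout.

In Section \ref{S:ideas} we explain the method, extend the theorem to zero boundary values, and specialize to $d=2$.

\section{Theorem \ref{T1}: main ideas and extension to boxes}\label{S:ideas}

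The potential $V_u(z):=V(u+z)-V(u)-DV(u)\cdot z$ satisfies Assumption \ref{A} with the same constants. Passing from $V(u+\cdot)$ to $V_u$ only multiplies (\ref{Z}) by $e^{NV(u)}$. Unless a tilt is displayed, we therefore assume
\begin{equation}\label{norm}
u=0,\qquad V(0)=0,\qquad DV(0)=0 .
\end{equation}

\subsection{Representation formula}\label{SS:rep}
Fix a radial function $\kappa\in C_c^\infty(\{|x|<1\})$ with $\int\kappa=1$ and Fourier transform $\hat\kappa\ge0$. For a screening length $\ell\ge1$ set $m_\ell(x):=\ell^{-d-2}\kappa(x/\ell)$, $x\in\Z^d$. By Poisson summation,
\[
\hat m_\ell(q):=\sum_xm_\ell(x)e^{-iq\cdot x}=\ell^{-2}\sum_{k\in\Z^d}\hat\kappa(\ell(q+2\pi k))\ge0 .
\]
Hence for $q\in[-\pi,\pi]^d$, every $n$ and every multi-index $\beta$,
\begin{equation}\label{symbol}
|q|^2+\hat m_\ell(q)\gtrsim|q|^2+\ell^{-2},\qquad
|\ell\partial_\ell\hat m_\ell(q)|+\ell^{-|\beta|}|\partial_q^\beta\hat m_\ell(q)|\lesssim_{n,\beta}\frac{\ell^{-2}}{(1+\ell|q|)^{n}} .
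\end{equation}
Let $\X$ be the space of functions on $\T$, and let $M_\ell$ be convolution with $m_\ell$. This operator gives a mass to the waves longer than $\ell$ and barely affects shorter ones. Regulators of this type are familiar from the functional renormalization group \cite{We}. Note that $M_1=\kappa(0)\,{\rm id}$ with $\kappa(0)>0$.

For all $\ell\ge0$ we put $\bar\ell:=\max\{\ell,1\}$ and
\[
U_\ell(\phi):=\min\{\ell,1\}\sum_{x\in\T}V(\nabla\phi(x))+\frac12\sum_{x\in\T}\phi(x)M_{\bar\ell}\phi(x),\qquad Z_\ell:=\int_\X e^{-U_\ell}.
\]
We write $\langle\cdot\rangle$ for the expectation under $Z_\ell^{-1}e^{-U_\ell}d\phi$. Differentiating under the integral gives
\begin{equation}\label{y}
y_\ell:=\frac{d}{d\ell}\log Z_\ell=\sum_{x\in\T}\langle o_\ell(x)\rangle,\qquad
o_\ell(x):=\begin{cases}-V(\nabla\phi(x))&\text{if }\ell<1,\\ -\frac12\phi(x)\,(\partial_\ell M_\ell)\phi(x)&\text{if }\ell>1.\end{cases}
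\end{equation}

Let $\mathcal Q:=\Lambda^*\cap(-\pi,\pi]^d$ and $f_q(x):=\cos(q\cdot x)+\sin(q\cdot x)$. The functions $N^{-1/2}f_q$, $q\in\mathcal Q$, form an orthonormal basis of $\X$ with $M_\ell f_q=\hat m_\ell(q)f_q$. For $\ell>1$ we thus have
\begin{equation}\label{yF}
y_\ell=-\frac12\sum_{q\in\mathcal Q}\partial_\ell\hat m_\ell(q)\,S_\ell(q),\qquad S_\ell(q):=\frac1N\Big\langle\Big(\sum_xf_q\phi\Big)^2\Big\rangle .
\end{equation}
This is our version of the representation formula of \cite{CJOX}. Indeed, if $\frac\lambda2|z|^2$ is split off from $V$, then $Z_\ell$ becomes, up to an explicit factor, an expectation under a Gaussian ensemble. Its spectrum is that of $(\lambda\nabla^*\nabla+M_\ell)^{-1}$ on $\Z^d$, restricted to the dual lattice, which is the periodization used there. Formula (\ref{yF}) is Price's formula for this family, after two Gaussian integrations by parts. Unlike \cite{CJOX}, we vary the screening length and keep the period fixed.

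Now let $V'$ be a second potential, and mark its quantities by a prime. We claim that
\begin{equation}\label{rep}
\log\frac{Z}{Z'}=\int_0^\infty(y_\ell-y'_\ell)\,d\ell .
\end{equation}
First, $Z_0=Z_0'$. Second, $U_\ell$ splits into a quadratic function of the spatial mean of $\phi$, which does not involve $V$, and a function of the mean-free part. As $\ell\uparrow\infty$ we have $0\le M_\ell\to0$. So the integral over the mean-free part converges to $Z$, times a Jacobian that does not involve $V$. Hence $Z_\ell/Z_\ell'\to Z/Z'$, which gives (\ref{rep}).

\subsection{Approximation by homogenization}\label{SS:hom}
We shall use (\ref{rep}) with $V'(z)=\frac12z\cdot Az$, where $A$ is the homogenized matrix. For this potential $S'_\ell=1/\nu_\ell$, where
\[
\nu_\ell(q):=\alpha(q)+\hat m_\ell(q),\qquad\alpha(q):=\overline{\xi(q)}\cdot A\,\xi(q),\qquad\xi_j(q):=e^{iq_j}-1 .
\]
The symbol $\alpha$ is real and even.

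Two mechanisms control the integrand in (\ref{rep}). For $\ell\ll L$, the screened field does not feel the period. Then $y_\ell-y'_\ell$ is proportional to $N$ up to an exponentially small error, and only contributes to $\sigma$. For $\ell\gg1$, the sum (\ref{yF}) effectively contains about one wave vector per volume $\min\{\ell,L\}^d$. For each of them $S_\ell$ is a Fourier coefficient of an averaged Green function, and homogenization gives $S_\ell\approx1/\nu_\ell$.

The two regimes overlap. Moreover, only $L^{o(1)}$ waves per volume $L^d$ lie outside the first regime, so that any algebraic rate of homogenization suffices. An ordinary mass term would not achieve this, because all $N$ wave vectors would then enter (\ref{yF}).

\subsection{Extension to zero boundary values}\label{SS:box}
Let $V$ be classical, and let $\Sigma\subset\T$ be the union of the hyperplanes $\{x_i=0\}$. Its complement is the box $\prod_i\{1,\dots,L_i-1\}$. We define $Z^0(\bL)$ as in (\ref{Z}), with $u=0$ and with $\phi=0$ on all of $\Sigma$. This is the partition function with zero boundary values. We call a polynomial \emph{multi-affine} if it has degree at most one in each variable.

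\begin{theorem}\label{T2}
Let $V$ be classical and satisfy Assumption \ref{A}. Then $D^2\sigma(0)=\bar a\,{\rm id}$ for some $\bar a>0$. Let $Z^0_{\bar a}$ be the partition function with zero boundary values for the potential $\frac{\bar a}2|z|^2$. There is a multi-affine polynomial $P$ such that, with $\theta$ and $C$ as in Theorem \ref{T1},
\[
\big|\log Z^0(\bL)-\log Z^0_{\bar a}(\bL)-P(\bL)\big|\le C\,N\,L^{-d-\theta}\qquad\text{for }L\ge C .
\]
\end{theorem}

The coefficients of $P$ are the free energies attached to the bulk, the faces, the edges, and so on down to the corners. Everything else, including all logarithmic terms, agrees with the Gaussian model.

We prove both theorems at once, and speak of the \emph{periodic} and the \emph{pinned} case. In the pinned case the objects of Subsection \ref{SS:rep} are modified as follows.
\begin{itemize}
\item $\X$ is the space of functions on $\T$ that vanish on $\Sigma$.
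\item $M_\ell\phi$ is the restriction to the box of $m_\ell*\tilde\phi$. Here $\tilde\phi$ is the extension of $\phi$ to $\Z^d$ by odd reflection in the faces of the box.
\item $\mathcal Q:=\prod_i\frac\pi{L_i}\{1,\dots,L_i-1\}$, and $f_q(x):=\prod_i\sqrt2\sin(q_ix_i)$ for $0\le x_i<L_i$.
\end{itemize}
Then (\ref{y}), (\ref{yF}) and (\ref{rep}) remain valid, with $Z^0$ in place of $Z$. In the periodic case we set $\Sigma:=\emptyset$. In both cases $\Pi$ denotes multiplication by the indicator function of $\T\setminus\Sigma$. We have $\Pi\nabla^*A\nabla f_q=\alpha(q)f_q$, where in the pinned case we use that $A$ is scalar.

\subsection{The planar case}
\begin{corollary}\label{C}
Let $d=2$, let $V$ satisfy Assumption \ref{A}, and put
\[
A:=D^2\sigma(u),\qquad\tau:=\frac{L_2}{L_1}\,\frac{-A_{12}+i\sqrt{\det A}}{A_{22}} .
\]
i) If $L\uparrow\infty$ with bounded aspect ratio, then
\[
Z(\bL,u)=e^{-N\sigma(u)}\,\frac{(\det A)^{1/4}}{\sqrt{2\pi\,{\rm Im}\,\tau}\;|\eta(\tau)|^2}\,\big(1+O(L^{-\theta})\big).
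\]
ii) If $L_2\ge L_1^2$ and $L_1\uparrow\infty$, then
\[
-\frac1N\log Z(\bL,u)=\sigma(u)-\frac{\sqrt{\det A}}{A_{22}}\,\frac{\pi}{6L_1^2}+O(L_1^{-2-\theta}).
\]
For classical $V$ and $u=0$ the prefactor $\sqrt{\det A}/A_{22}$ equals one, so that ${\sf c}=1$.

\noindent iii) If $V$ is classical, there are constants $\sigma_1,\sigma_0$ such that for $L\uparrow\infty$ with bounded aspect ratio
\[
\log Z^0(\bL)=-\sigma(0)L_1L_2-\sigma_1(L_1+L_2)-\sigma_0+\frac14\log L_1-\frac12\log\eta\Big(i\frac{L_2}{L_1}\Big)+o(1).
\]
\end{corollary}

\begin{proof}
By Kronecker's limit formula, the regularized determinant of the Laplacian on a flat torus of modulus $\tau$ equals ${\rm area}\cdot{\rm Im}\,\tau\,|\eta(\tau)|^4$, see \cite{OPS}. The substitution $x\mapsto A^{-1/2}x$ turns $-\nabla\cdot A\nabla$ into the Laplacian on a torus with area $N(\det A)^{-1/2}$ and the stated modulus. Thus i) follows from (\ref{main}). So does ii), because $\log|\eta(\tau)|=-\frac\pi{12}{\rm Im}\,\tau+O(1)$ for large ${\rm Im}\,\tau$.

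For iii) we use the result of Duplantier and David \cite{DD}, see also \cite{Ke}. For bounded aspect ratio and suitable constants $c_0,c_1,c_2$, the logarithm of the determinant of the discrete Dirichlet Laplacian on the box is
\[
c_2L_1L_2+c_1(L_1+L_2)+c_0-\tfrac12\log L_1+\log\eta(iL_2/L_1)+o(1).
\]
We insert this into Theorem \ref{T2}, where $P$ may be taken symmetric. The bulk coefficient is identified at the end of Subsection \ref{SS:concl}.
\end{proof}

\section{Structure of the proof of Theorems \ref{T1} and \ref{T2}}

In Subsection \ref{SS:apriori} we collect a priori bounds. Subsections \ref{SS:loc} to \ref{SS:two} state the two mechanisms of Subsection \ref{SS:hom} in rigorous form, and Subsection \ref{SS:concl} combines them. The proofs of the intermediate results are given in Section \ref{S:proofs}.

The constants $c$ and $C$, and those implicit in $\lesssim$, depend only on $d,\lambda,\gamma$. We always assume $L\ge C$, and abbreviate
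\[
r:=\min\{\ell,L\}.
\]

\subsection{Langevin dynamics and a priori bounds}\label{SS:apriori}
For random fields on $\T$ we write
\[
(v,w):=\frac1N\sum_x\langle v\cdot w\rangle,\qquad\|v\|_p^p:=\frac1N\sum_x\langle|v|^p\rangle,\qquad\|v\|:=\|v\|_2,
\]
\[
\|v\|_*^2:=\|\nabla v\|^2+\bar\ell^{\,-2}\|v\|^2 .
\]

Following \cite{FS}, we couple different Gibbs measures through their Langevin dynamics. Let $B(x,\cdot)$, $x\in\T$, be independent two-sided Brownian motions. Let $U$ be a function on $\X$ whose Hessian is bounded and uniformly positive. Then the equation
\[
d\phi=-\partial U(\phi)\,dt+\sqrt2\,\Pi\,dB
\]
is a strict contraction. Starting it at time $-\infty$ yields a solution that is a shift-covariant function of the increments of $B$. At each time this solution has the law proportional to $e^{-U}d\phi$. In the periodic case it is also stationary in space if $U$ is translation invariant. We call it the \emph{stationary solution} for $U$, and we extend $\langle\cdot\rangle$ to the expectation over $B$.

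The difference $v$ of two stationary solutions is $C^1$ in time and has all moments. By stationarity, $(v,\partial_tv)=0$. Together with (\ref{symbol}), this gives the energy estimate
\begin{equation}\label{energy}
\|v\|_*^2\lesssim(v,\partial_tv)+(\nabla v,a\nabla v)+(v,M_\ell v).
\end{equation}
It holds for $\ell\ge1$, every such time-stationary $C^1$ process $v$ in $\X$, and every matrix field $a$ with $\lambda\le a\le\lambda^{-1}$. We shall also use $\|M_\ell v\|\lesssim\ell^{-2}\|v\|$.

\begin{lemma}\label{L:apriori}
i) For all $\ell\ge0$ we have $\langle\phi(x)\rangle=0$, $\langle\phi(x)^2\rangle\lesssim\bar\ell^{\,2}$ and $|y_\ell|\lesssim N$.

\noindent ii) For $\ell\ge1$ we have $\sum_{q\in\mathcal Q}(1+\ell|q|)^{-d-1}\lesssim Nr^{-d}$. For $\ell\ge L$ and any two potentials as in Assumption \ref{A}, both classical in the pinned case,
\begin{equation}\label{tail}
|y_\ell-y'_\ell|\lesssim N\ell^{-2}L^{1-d}.
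\end{equation}
iii) In the periodic case, for $1\le\ell\le L^{5/4}$ and every random vector field $w$,
\begin{equation}\label{weak}
\|\phi\|\lesssim r^{1/4},\qquad\big|\big(w,DV(\nabla\phi)-\langle DV(\nabla\phi)\rangle\big)\big|\lesssim r^{1/4}\|w\|_* .
\end{equation}
\end{lemma}

\subsection{Short screening lengths: locality}\label{SS:loc}

\begin{proposition}\label{P:loc}
For every $\ell\ge0$ there is a multi-affine polynomial $P_\ell$, measurable in $\ell$, such that
\begin{equation}\label{loc}
|y_\ell-P_\ell(\bL)|\lesssim NL^Ce^{-cL/\bar\ell}\qquad\text{provided }L\ge C\bar\ell .
\end{equation}
In the periodic case $P_\ell(\bL)=b_\ell N$ for some number $b_\ell$. In the pinned case the coefficient of $N$ in $P_\ell$ is the same number $b_\ell$.

Moreover, in the periodic case $\langle DV(\nabla\phi(0))\rangle$ has a limit as $L\uparrow\infty$. For $L\ge C\bar\ell$ it differs from this limit by at most $CL^Ce^{-cL/\bar\ell}$.
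\end{proposition}

\subsection{Correctors}\label{SS:corr}
In this subsection we are in the periodic case with $\ell\ge1$. Let $\phi_u$ be the stationary solution for $U_\ell$ with the potential $V(u+\cdot)$. Its mean flux is
\[
\bar J_{\ell,\bL}(u):=\langle DV(u+\nabla\phi_u(0))\rangle ,
\]
which is the gradient in $u$ of $-\frac1N\log Z_\ell$ for this potential.

Armstrong and Dario \cite{AD} use the fields $\phi_u$ as correctors for the nonlinear dynamics. We use their difference quotients as correctors for the linearized dynamics. For a unit vector $e$ and $0<|h|\le1$ define
\begin{equation}\label{chi}
\chi:=\frac{\phi_{u+he}-\phi_u}h,\qquad a_\chi:=\int_0^1D^2V\big(u+\nabla\phi_u+th(e+\nabla\chi)\big)dt,\qquad Q:=a_\chi(e+\nabla\chi).
\end{equation}
Subtracting the two Langevin equations yields
\begin{equation}\label{chieq}
\partial_t\chi+\nabla^*Q+M_\ell\chi=0,\qquad Q=\frac{DV(u+he+\nabla\phi_{u+he})-DV(u+\nabla\phi_u)}h .
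\end{equation}
The next lemma is an estimate of Meyers type \cite{Me}. Such estimates are used to control linearization errors in \cite{AFK,AW}.

\begin{lemma}\label{L:meyers}
There is $p=p(d,\lambda)>2$ such that $\|\nabla\chi\|_p\lesssim1$.
\end{lemma}

We define $p_*$ by $\frac1p+\frac1{p_*}=\frac12$, and set $\theta_0:=\min\{\gamma,2/p_*\}$. Assumption \ref{A} implies $|D^2V(z)-D^2V(z')|\lesssim|z-z'|^{\theta_0}$. Since $\theta_0p_*\le2$, it follows that for all random vector fields $z,z',b,b'$
\begin{equation}\label{coef}
\Big\|\int_0^1D^2V(z+tb)dt-\int_0^1D^2V(z'+tb')dt\Big\|_{p_*}\lesssim\big(\|z-z'\|+\|b\|+\|b'\|\big)^{\theta_0}.
\end{equation}

\begin{lemma}\label{L:flux}
There is $\bar J\in C^1(\R^d;\R^d)$ with symmetric derivative, $\lambda\le D\bar J\le\lambda^{-1}$, such that for $1\le\ell\le L^{5/4}$ and all $u,e,h$ as above
\begin{equation}\label{flux}
|\bar J_{\ell,\bL}(u)-\bar J(u)|\lesssim r^{-3/8},\qquad\Big|\frac{\bar J(u+he)-\bar J(u)}h-D\bar J(u)e\Big|\lesssim|h|^{\theta_0}.
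\end{equation}
If $V$ is classical, then $D\bar J(0)$ is a multiple of the identity.
\end{lemma}

From now on $A:=D\bar J(0)$. We shall see in Subsection \ref{SS:concl} that $\bar J=D\sigma$.

\subsection{Long screening lengths: homogenization of the spectrum}\label{SS:two}

\begin{proposition}\label{P:hom}
Let $\theta_1:=\theta_0/8$. In both the periodic and the pinned case, for $1\le\ell\le L^{5/4}$ and all $q\in\mathcal Q$,
\[
|\nu_\ell(q)S_\ell(q)-1|\lesssim(1+\ell|q|)^3\,r^{-\theta_1}.
\]
\end{proposition}

\subsection{From the representation formula to the theorems}\label{SS:concl}
Let $V'(z)=\frac12z\cdot Az$, which satisfies Assumption \ref{A}. We put $E_\ell:=y_\ell-y'_\ell$. In this subsection $P_\ell$ denotes the difference of the two polynomials from Proposition \ref{P:loc}, so that (\ref{loc}) holds for $E_\ell$.

By (\ref{symbol}) we have $\nu_\ell\gtrsim\ell^{-2}$ and $|\partial_\ell\hat m_\ell|\lesssim\ell^{-3}(1+\ell|q|)^{-d-4}$. Hence (\ref{yF}), Proposition \ref{P:hom} and Lemma \ref{L:apriori} ii) give
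\begin{equation}\label{E}
|E_\ell|\lesssim N\ell^{-1}r^{-d-\theta_1}\qquad\text{for }1<\ell\le L^{5/4}.
\end{equation}

\medskip

{\sc Step 1. The coefficients of $P_\ell$.}
A multi-affine polynomial is determined by its values on $\{R,2R\}^d$. If these values are bounded by $B$, then its coefficient of $\prod_{i\in I}L_i$ is $O(BR^{-|I|})$.

For $\ell\ge C$ we choose $R:=\lceil\ell^{1+\theta_1/(2d)}\rceil$. By (\ref{loc}) and (\ref{E}), on $\{R,2R\}^d$
\[
|P_\ell|\lesssim R^d\ell^{-1-d-\theta_1}+R^Ce^{-cR/\ell}\lesssim\ell^{-1-\theta_1/2}.
\]
For $\ell\le C$ we take for $R$ a large constant and use $|E_\ell|\lesssim N$. In both cases, the coefficient $P_{\ell,I}$ of $\prod_{i\in I}L_i$ satisfies
\begin{equation}\label{Pcoef}
|P_{\ell,I}|\lesssim\bar\ell^{\,-1-|I|-\theta_1/2}.
\end{equation}
In particular, $P:=\int_0^\infty P_\ell\,d\ell$ is a well-defined multi-affine polynomial.

\medskip

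{\sc Step 2. Comparison with the Gaussian model.}
Let $\epsilon:=\theta_1/(4d)$ and $\ell_*:=L^{1-\epsilon}$. By (\ref{rep}),
\[
\log\frac Z{Z'}-P(\bL)=\int_0^{\ell_*}(E_\ell-P_\ell(\bL))\,d\ell+\int_{\ell_*}^\infty E_\ell\,d\ell-\int_{\ell_*}^\infty P_\ell(\bL)\,d\ell .
\]
By (\ref{loc}), the first term is $O(NL^Ce^{-cL^\epsilon})$. By (\ref{E}) and (\ref{tail}), the second term is bounded by a multiple of
\[
N\ell_*^{-d-\theta_1}\log L+NL^{-d-1/4}\lesssim NL^{-d-\theta_1/4}.
\]
For the third term we use (\ref{Pcoef}) and $\prod_{i\in I}L_i\le NL^{|I|-d}$. This gives the bound
\[
\sum_INL^{|I|-d}\ell_*^{-|I|-\theta_1/2}\lesssim NL^{-d+\epsilon d-(1-\epsilon)\theta_1/2}\le NL^{-d-\theta_1/8}.
\]
With $\theta:=\theta_1/8$ we have shown, in both cases,
\begin{equation}\label{compare}
\Big|\log\frac Z{Z'}-P(\bL)\Big|\lesssim NL^{-d-\theta}.
\end{equation}

\medskip

{\sc Step 3. Conclusion.}
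In the periodic case $P=bN$ for some number $b$. The matrix $\nabla^*A\nabla$ is symmetric and its kernel consists of the constants. Its principal minors of order $N-1$ therefore equal $N^{-1}\prod_{q\ne0}\alpha(q)$, so that
\[
\log Z'=\frac{N-1}2\log2\pi+\frac12\log N-\frac12\sum_{q\in\mathcal Q\setminus\{0\}}\log\alpha(q).
\]
We insert this and Lemma \ref{L:gauss} from the appendix into (\ref{compare}). This shows that the limit (\ref{sigma}) exists, with
\begin{equation}\label{sigmab}
\sigma(0)=-b-\frac12\log2\pi+\frac12\int_{[-\pi,\pi]^d}\log\alpha\,\frac{dq}{(2\pi)^d},
\end{equation}
and that (\ref{main}) holds with $A$ in place of $D^2\sigma(0)$. Applied to $V_u$, the argument gives the same at every tilt, with the matrix $D\bar J(u)$.

It remains to show $\bar J=D\sigma$. Take $\bL=(L,\dots,L)$ and $\ell=L^{5/4}$. By (\ref{tail}) applied to $V_u$ and $V_{u'}$, the quantity $\log(Z_\ell(u)/Z_\ell(u'))$ differs from $\log(Z(u)/Z(u'))$ by $O(L^{-1/4})$. By (\ref{flux}), the gradient of $-\frac1N\log Z_\ell$ converges to $\bar J$ uniformly in $u$. Hence $D\sigma=\bar J\in C^1$, and Theorem \ref{T1} is proved.

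In the pinned case, (\ref{compare}) is Theorem \ref{T2}. By Proposition \ref{P:loc}, the coefficient of $N$ in $P$ is again $b$. By convergence of Riemann sums, $\frac1N\log Z^0_{\bar a}$ tends to $-\sigma(0)-b$, see (\ref{sigmab}). So the bulk term in Corollary \ref{C} iii) is $-\sigma(0)N$. \qed

\section{Proofs}\label{S:proofs}

\subsection{Proof of Lemma \ref{L:apriori}: Variance bounds}
We use the inequality of Brascamp and Lieb \cite{BL}. If $D^2U\ge\mathcal B$ for a constant positive definite matrix $\mathcal B$, then under the law proportional to $e^{-U}$
\[
\Var F\le\langle\partial F\cdot\mathcal B^{-1}\partial F\rangle .
\]
For $U_\ell$ we may take $\mathcal B=\lambda\Pi\nabla^*\nabla+M_\ell$ if $\ell\ge1$, and $\mathcal B=\kappa(0)\,{\rm id}$ if $\ell<1$.

\medskip

{\sc Step 1. Proof of i).}
In the pinned case $U_\ell$ is even, so $\langle\phi\rangle=0$. In the periodic case $\langle\phi(x)\rangle$ does not depend on $x$. Summing the identity $\langle\partial U_\ell\rangle=0$ over $\T$ gives $\hat m_{\bar\ell}(0)\langle\phi(x)\rangle=0$, and $\hat m_{\bar\ell}(0)>0$. By (\ref{symbol}) we have $\mathcal B\gtrsim\bar\ell^{\,-2}$, whence $\langle\phi(x)^2\rangle\lesssim\bar\ell^{\,2}$. Together with (\ref{norm}) and $\sum_x|\partial_\ell m_\ell|\lesssim\ell^{-3}$, this bounds (\ref{y}) by $CN$. For later use we note that
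\begin{equation}\label{Sbound}
S_\ell(q)\lesssim(|q|^2+\ell^{-2})^{-1}\qquad\text{for }\ell\ge1 .
\end{equation}

{\sc Step 2. Proof of ii).}
In $[-t,t]$, the coordinate $q_i$ takes $O(1+tL_i)$ values, of which $O(tL_i)$ are nonzero. Therefore
\begin{equation}\label{count}
\#\{q\in\mathcal Q:|q|\le t\}\lesssim N(t+L^{-1})^d,\qquad\#\{q\in\mathcal Q:0<|q|\le t\}\lesssim Nt(t+L^{-1})^{d-1}.
\end{equation}
Summing the first bound over $t=2^n/\ell$, $n\ge0$, gives the first claim.

In the periodic case the spatial mean of $\phi$ is Gaussian, with $S_\ell(0)=1/\hat m_\ell(0)$ for every potential. So the term $q=0$ drops out of $y_\ell-y_\ell'$. By (\ref{yF}), (\ref{symbol}), (\ref{Sbound}) and the second bound in (\ref{count}), for $\ell\ge L$
\[
|y_\ell-y'_\ell|\lesssim\ell^{-1}\sum_{q\ne0}(1+\ell|q|)^{-d-1}\lesssim N\ell^{-2}L^{1-d}.
\]

{\sc Step 3. Proof of iii).}
We sum (\ref{count}) over dyadic $t$ between $\ell^{-1}$ and $C$. Since $d\ge2$ and $\ell\le L^{5/4}$,
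\begin{equation}\label{trace}
\frac1N\sum_{q\in\mathcal Q}\frac1{|q|^2+\ell^{-2}}\lesssim\log(2+\ell)+\frac{\ell^2}{L^2}\lesssim r^{1/2}.
\end{equation}
With (\ref{Sbound}) this gives the first bound in (\ref{weak}).

Let $J$ be the $i$-th component of $DV(\nabla\phi)$. The derivative of $\sum_xf_qJ$ with respect to $\phi$ is $\nabla^*G$, where $G:=f_qD^2V(\nabla\phi)e_i$. Since $\nabla\mathcal B^{-1}\nabla^*\le\lambda^{-1}$, we get $\Var\sum_xf_qJ\lesssim N$. Expanding in the basis $f_q$ and using (\ref{trace}), we find
\[
\|(\nabla^*\nabla+\ell^{-2})^{-1/2}(J-\langle J\rangle)\|^2\lesssim r^{1/2}.
\]
The second bound in (\ref{weak}) follows by the Cauchy--Schwarz inequality. \qed

\subsection{Proof of Proposition \ref{P:loc}: Coupling of two domains}
Distances are measured in the maximum norm on $\T$, and $B_R(x)$ denotes the corresponding ball. The kernel of $M_{\bar\ell}$ is symmetric, has range at most $\bar\ell$, and has absolute row sums $O(\bar\ell^{\,-2})$. Its row at $x$ depends on the domain only through the hyperplanes of $\Sigma$ within distance $\bar\ell$ of $x$. The same holds for $\ell\,\partial_\ell M_\ell$.

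\medskip

{\sc Step 1. Weighted coercivity.}
The argument is that of Combes and Thomas \cite{CT}. Let $\lambda\le a\le\lambda^{-1}$ and
\[
\mathcal A:=\min\{\ell,1\}\,\Pi\nabla^*a\nabla+M_{\bar\ell},\qquad\omega:=\exp(-\beta\,{\rm dist}(\cdot,x)/\bar\ell).
\]
We claim that for a sufficiently small constant $\beta>0$ and all $w\in\X$
\begin{equation}\label{CTest}
\sum\omega^2w\,\mathcal Aw\gtrsim\bar\ell^{\,-2}\sum\omega^2w^2 .
\end{equation}
Put $v:=\omega w$. For both signs,
\[
\omega^{\mp1}\nabla_i(\omega^{\pm1}v)=\nabla_iv+O(\beta/\bar\ell)\,|v(\cdot+e_i)| .
\]
By Young's inequality,
\[
\sum\nabla(\omega v)\cdot a\nabla(\omega^{-1}v)\ge\frac\lambda2\sum|\nabla v|^2-C\beta^2\bar\ell^{\,-2}\sum v^2 .
\]
By Schur's test, $\sum\omega v\,M_{\bar\ell}(\omega^{-1}v)\ge\sum vM_{\bar\ell}v-C\beta\bar\ell^{\,-2}\sum v^2$. Now (\ref{CTest}) follows from (\ref{symbol}) if $\ell\ge1$, and from $M_1=\kappa(0)\,{\rm id}$ if $\ell<1$.

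\medskip

{\sc Step 2. Local observables.}
Let $R\ge C\bar\ell$. Consider two domains, each periodic or pinned, with all side lengths at least $4R$. Suppose that $x$ and $\tilde x$ are sites such that the translation from $B_R(x)$ to $B_R(\tilde x)$ maps the two pinned sets onto each other. We claim that
\begin{equation}\label{local}
|\langle o_\ell(x)\rangle-\langle\tilde o_\ell(\tilde x)\rangle|+|\langle DV(\nabla\phi(x))\rangle-\langle DV(\nabla\tilde\phi(\tilde x))\rangle|\lesssim R^Ce^{-cR/\bar\ell}.
\end{equation}

We identify the two balls and drive the two stationary solutions by the same Brownian motions there. Let $\delta:=\phi-\tilde\phi$ on $B_R(x)$, extended by zero. Then $\partial_t\delta+\mathcal A\delta=0$ on $B_{3R/4}(x)$. Here $a:=\int_0^1D^2V(\nabla\tilde\phi+t\nabla\delta)dt$ on $B_{R-1}(x)$, and $a:={\rm id}$ elsewhere.

Let $\psi$ be the indicator function of $B_{R/2}(x)$ and $w:=\psi\delta$. Then
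\[
\partial_tw+\mathcal Aw=\rho:=\mathcal A(\psi\delta)-\psi\mathcal A\delta .
\]
The function $\rho$ vanishes on $B_{R/4}(x)$. Since $\mathcal A$ is bounded, Lemma \ref{L:apriori} i) gives $\sum\langle\rho^2\rangle\lesssim R^d\bar\ell^{\,2}$. We test with $\omega^2w$ and take the expectation. The time derivative drops out by stationarity, and (\ref{CTest}) yields
\[
\sum\langle\omega^2w^2\rangle\lesssim\bar\ell^{\,4}\sum\langle\omega^2\rho^2\rangle\lesssim R^Ce^{-cR/\bar\ell}.
\]
On $B_{\bar\ell}(x)$ we have $\omega\gtrsim1$ and $w=\delta$. The observables in (\ref{local}) depend only on the field in this ball, and their derivatives grow at most linearly. So (\ref{local}) follows from the Cauchy--Schwarz inequality and Lemma \ref{L:apriori} i).

The last assertion of the proposition is the case $R=\lfloor L/4\rfloor$ of (\ref{local}) for two tori.

\medskip

{\sc Step 3. Construction of $P_\ell$.}
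Let $R\ge C\bar\ell$ be a power of $2$, and let $L\ge4R$. In the pinned case we assign to each site $x$ a type $(t_1,\dots,t_d)$. We put $t_i:=x_i$ if $x_i$ has a representative in $[-R,R]$, and $t_i:=*$ otherwise. Two sites of the same type, in possibly different boxes, satisfy the hypothesis of Step 2. The number of sites of a given type is $\prod_{i:t_i=*}(L_i-2R-1)$. In the periodic case all $N$ sites have the type $(*,\dots,*)$.

We replace each term of (\ref{y}) by its value at a fixed site of the same type in the domain $(4R,\dots,4R)$. This produces a multi-affine polynomial $P^R_\ell$ with
\[
|y_\ell-P_\ell^R(\bL)|\lesssim NR^Ce^{-cR/\bar\ell}\qquad\text{for }L\ge4R .
\]
We evaluate this estimate for $R$ and for $2R$ on $\{8R,16R\}^d$. It follows that all coefficients of $P^R_\ell-P^{2R}_\ell$ are $O(R^Ce^{-cR/\bar\ell})$. Hence $P_\ell:=\lim_{R\uparrow\infty}P^R_\ell$ exists, and the coefficients of $P_\ell-P^R_\ell$ obey a bound of the same form. Choosing $R\in(L/8,L/4]$ gives (\ref{loc}).

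In the periodic case $P_\ell^R$ is a multiple of $N$. In both cases, the coefficient of $N$ in $P^R_\ell$ is the value of $\langle o_\ell\rangle$ at a site of type $(*,\dots,*)$. By (\ref{local}), these values have the same limit $b_\ell$. Measurability in $\ell$ is inherited from $P_\ell^R$. \qed

\subsection{Proof of Lemma \ref{L:meyers}: Higher integrability}
Let $\mathcal K$ be the operator on vector fields over $\R\times\Z^d$ given by
\[
\mathcal K:=\lambda^{-1}\nabla(\partial_t+\lambda^{-1}\nabla^*\nabla+M_\ell)^{-1}\nabla^*,\qquad\hat{\mathcal K}(\omega,q)=\frac{\lambda^{-1}\,\xi(q)\otimes\overline{\xi(q)}}{i\omega+\lambda^{-1}|\xi(q)|^2+\hat m_\ell(q)} .
\]
Its norm on $L^2$ is at most $1$. By (\ref{symbol}), the denominator is at least $c(|\omega|+|q|^2+\ell^{-2})$ in modulus, and $|q^\beta\partial_q^\beta\hat m_\ell|\lesssim\ell^{-2}$. Consequently, uniformly in $\ell\ge1$,
\[
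|\omega^kq^\beta\partial_\omega^k\partial_q^\beta\hat{\mathcal K}|\lesssim1\qquad\text{for }k\in\{0,1\},\ \beta\in\{0,1\}^d,\ q\in[-\pi,\pi]^d .
\]
This is the hypothesis of the Marcinkiewicz multiplier theorem \cite[Chapter IV, \S6]{St}, whose conclusion passes to the lattice by the sampling principle \cite[Section 2]{MSW}. It shows that $\mathcal K$ is bounded on $L^4(\R\times\Z^d)$, with a norm depending only on $d$ and $\lambda$. By Riesz--Thorin interpolation there is $p>2$ such that
\[
(1-\lambda^2)\|\mathcal K\|_{L^p\to L^p}\le1-\tfrac12\lambda^2 .
\]

For fixed $\ell$, the operator $\mathcal K$ is a convolution with an integrable kernel. Let $g$ be a space-time stationary random field. Apply the $L^p$ bound to the restriction of $g$ to a large box, divide by the volume, and let the box grow. This gives $\|\mathcal Kg\|_p\le\|\mathcal K\|_{L^p\to L^p}\|g\|_p$.

We regard $\chi$ as a periodic field on $\Z^d$. By Duhamel's formula, (\ref{chieq}) becomes
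\[
\nabla\chi=\mathcal K\big(({\rm id}-\lambda a_\chi)\nabla\chi-\lambda a_\chi e\big).
\]
Here $|{\rm id}-\lambda a_\chi|\le1-\lambda^2$, and $\|\nabla\chi\|_p$ is finite because $\phi_u$ and $\phi_{u+he}$ have all moments. So the term with $\nabla\chi$ on the right-hand side can be absorbed. \qed

\subsection{Proof of Lemma \ref{L:flux}: The homogenized matrix}\

{\sc Step 1. Convergence of the mean flux.}
All bounds are uniform in $u$, since we may pass to $V_u$. Let $1\le\ell\le\ell'\le\min\{2\ell,L^{5/4}\}$. Let $\phi$ and $\phi'$ be the stationary solutions for $U_\ell$ and $U_{\ell'}$ on the same torus. Their difference $\delta$ solves
\[
\partial_t\delta+\nabla^*a\nabla\delta+M_\ell\delta=(M_{\ell'}-M_\ell)\phi'
\]
for some $\lambda\le a\le\lambda^{-1}$. By (\ref{energy}) and (\ref{weak}), $\|\nabla\delta\|\lesssim\ell^{-1}\|\phi'\|\lesssim\ell^{-3/4}$. Summing over dyadic scales, we obtain
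\begin{equation}\label{dyadic}
|\bar J_{\ell,\bL}-\bar J_{\ell_0,\bL}|\lesssim\ell_0^{-3/4}\qquad\text{for }1\le\ell_0\le\ell\le L^{5/4}.
\end{equation}
By Proposition \ref{P:loc}, $\bar J_{\ell,\bL}$ has a limit $\bar J_\ell$ as $L\uparrow\infty$. By (\ref{dyadic}), $\bar J:=\lim_{\ell\uparrow\infty}\bar J_\ell$ exists and $|\bar J_\ell-\bar J|\lesssim\ell^{-3/4}$. With $\ell_0:=\sqrt r$ we conclude
\[
|\bar J_{\ell,\bL}-\bar J|\le|\bar J_{\ell,\bL}-\bar J_{\ell_0,\bL}|+|\bar J_{\ell_0,\bL}-\bar J_{\ell_0}|+|\bar J_{\ell_0}-\bar J|\lesssim r^{-3/8}+L^Ce^{-c\sqrt L}\lesssim r^{-3/8}.
\]

{\sc Step 2. Differentiability.}
By (\ref{chieq}), $\langle Q\rangle$ is the difference quotient of $\bar J_{\ell,\bL}$. By Lemma \ref{L:meyers} it is bounded, so $\bar J$ is Lipschitz.

Let $\chi^\pm,a^\pm,Q^\pm$ be the objects (\ref{chi}) for the increments $\pm h$. Then $\delta:=\chi^+-\chi^-$ solves
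\[
\partial_t\delta+\nabla^*a^+\nabla\delta+M_\ell\delta=-\nabla^*G,\qquad G:=(a^+-a^-)(e+\nabla\chi^-).
\]
By H\"older's inequality, (\ref{coef}) and Lemma \ref{L:meyers}, $\|G\|\lesssim|h|^{\theta_0}$. Since $Q^+-Q^-=a^+\nabla\delta+G$, estimate (\ref{energy}) gives $\|Q^+-Q^-\|\lesssim|h|^{\theta_0}$. Taking expectations and passing to the limit,
\[
|\bar J(u+he)-2\bar J(u)+\bar J(u-he)|\lesssim|h|^{1+\theta_0}.
\]
Hence the difference quotients of $\bar J$ with increments $h$ and $h/2$ differ by $O(|h|^{\theta_0})$, uniformly in $u$. They therefore converge uniformly along $2^{-n}h$, and the limit is the distributional derivative. This shows $\bar J\in C^1$ and the second bound in (\ref{flux}).

\medskip

{\sc Step 3. Properties of $D\bar J$.}
The matrix $D\bar J$ is symmetric, because $\bar J$ is a uniform limit of gradients. Testing (\ref{chieq}) with $\chi$ and using $\langle\nabla\chi\rangle=0$ gives
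\[
e\cdot\langle Q\rangle\ge\langle(e+\nabla\chi)\cdot a_\chi(e+\nabla\chi)\rangle\ge\lambda .
\]
By the Cauchy--Schwarz inequality we also have $e\cdot\langle Q\rangle\le(\lambda^{-1}e\cdot\langle Q\rangle)^{1/2}$. Thus $\lambda\le D\bar J\le\lambda^{-1}$. If $V$ is classical, then $\bar J$ commutes with reflections and permutations of the coordinates, as one sees on cubic tori. So $D\bar J(0)$ is scalar. \qed

\subsection{Proof of Proposition \ref{P:hom}: Two-scale expansion}
We fix $q$ and abbreviate
\[
f:=f_q,\qquad\nu:=\nu_\ell(q),\qquad M:=M_\ell,\qquad k:=|q|+\ell^{-1},\qquad K:=\ell k,\qquad h:=r^{-1/8}.
\]
Let $\phi$ be the stationary solution for $U_\ell$ in the case under consideration. Let $\phi_0$ be the periodic stationary solution on $\T$, and $M^{\rm per}$ the periodic version of $M$. Let $\chi_j,a_j,Q_j$ be the objects (\ref{chi}) for $u=0$ and $e=e_j$. All these processes are driven by the same Brownian motions. Repeated indices are summed.

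By Lemmas \ref{L:apriori}, \ref{L:meyers} and \ref{L:flux}, we have $\langle\chi_j\rangle=0$ and $\|Q_j\|\lesssim1$, and for every random vector field $w$
\begin{equation}\label{input}
\|\chi_j\|\lesssim\frac{r^{1/4}}h,\qquad|(w,Q_j-\langle Q_j\rangle)|\lesssim\frac{r^{1/4}}h\|w\|_*,\qquad|\langle Q_j\rangle-Ae_j|\lesssim r^{-\theta_1}.
\end{equation}
Let $\Sigma^+$ be the set of sites within distance $3$ of $\Sigma$. It contains a fraction $O(L^{-1})$ of all sites. For $v\in\X$, the norm of $v$ on any layer of bounded width around $\Sigma$ is $O(\|\nabla v\|)$, since $v$ vanishes on $\Sigma$. In the periodic case all terms involving $\Sigma$ are absent.

\medskip

{\sc Step 1. The pinned field is close to the periodic one.}
We claim that
\begin{equation}\label{close}
\|\nabla\phi-\nabla\phi_0\|\lesssim r^{-1/4}.
\end{equation}
Only the pinned case needs an argument. The process $\delta:=\phi-\Pi\phi_0\in\X$ solves
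\[
\partial_t\delta+\Pi\nabla^*\tilde a\nabla\delta+M\delta=\Pi\nabla^*\tilde a\nabla(\phi_0-\Pi\phi_0)+\Pi M^{\rm per}\phi_0-M\Pi\phi_0
\]
for some $\lambda\le\tilde a\le\lambda^{-1}$. By (\ref{energy}), the spatial stationarity of $\phi_0$, and (\ref{weak}),
\[
\|\nabla\delta\|+\|\nabla(\phi_0-\Pi\phi_0)\|\lesssim\|\phi_0-\Pi\phi_0\|+\ell^{-1}\|\phi_0\|\lesssim(L^{-1/2}+\ell^{-1})r^{1/4}\lesssim r^{-1/4}.
\]

{\sc Step 2. Linear response.}
Let $\phi^s$ be the stationary solution for $U_\ell-s\nu\sum_xf\phi$, and put $W:=(\phi^s-\phi)/s$. Then
\begin{equation}\label{W}
\partial_tW+\Pi\nabla^*a\nabla W+MW=\nu f,\qquad a:=\int_0^1D^2V(\nabla\phi+ts\nabla W)\,dt .
\end{equation}
Since $\phi^s$ has the exponentially tilted law and $\langle\phi\rangle=0$, we have
\begin{equation}\label{resp}
\lim_{s\to0}(f,W)=\nu S_\ell(q).
\end{equation}
By (\ref{energy}), $\|\nabla W\|$ stays bounded as $s\to0$. So (\ref{coef}), (\ref{close}) and Lemma \ref{L:meyers} show that for all sufficiently small $s$
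\begin{equation}\label{aa}
\|a-a_j\|_{p_*}\lesssim(r^{-1/4}+h)^{\theta_0}\lesssim r^{-\theta_1}.
\end{equation}

{\sc Step 3. The residuum of the two-scale expansion.}
We set $g_j:=\Pi\nabla_jf$ and
\[
\widetilde W:=f+\chi_jg_j\in\X .
\]
We have $|\nabla f|+|g|\lesssim k$ on $\T$, and $g=\nabla f$ outside $\Sigma$. Outside $\Sigma^+$ we also have $|\nabla g|\lesssim k^2$ and $|\nabla\nabla g|\lesssim k^3$. By the discrete product rule,
\[
\nabla\widetilde W=g_j(e_j+\nabla\chi_j)+(\nabla f-g)+G,\qquad G_i:=\chi_j(\cdot+e_i)\nabla_ig_j .
\]
For a random $v\in\X$ we consider
\[
\mathcal R(v):=(v,\partial_t\widetilde W)+(\nabla v,a\nabla\widetilde W)+(v,M\widetilde W)-\nu(v,f).
\]
By the definition of $\nu$, the last term equals $(\nabla v,A\nabla f)+(v,Mf)$. For the first term we test (\ref{chieq}) with $vg_j$. Since gradients sum to zero over $\T$, we may subtract the constant $Ae_j$ from $Q_j$. With $w_{ij}:=v(\cdot+e_i)\nabla_ig_j$ this gives
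\[
(v,\partial_t\widetilde W)=-(g_j\nabla v,Q_j-Ae_j)-(w_{ij},e_i\cdot(Q_j-Ae_j))-(vg_j,M^{\rm per}\chi_j).
\]
Recalling $Q_j=a_j(e_j+\nabla\chi_j)$, we arrive at
\begin{equation}\label{res}
\begin{aligned}
\mathcal R(v)={}&\big(\nabla v,g_j(a-a_j)(e_j+\nabla\chi_j)\big)+\big(\nabla v,(a-A)(\nabla f-g)\big)+(\nabla v,aG)\\
&+\big[(v,M(\chi_jg_j))-(vg_j,M^{\rm per}\chi_j)\big]-\big(w_{ij},e_i\cdot(Q_j-Ae_j)\big).
\end{aligned}
\end{equation}

{\sc Step 4. Estimate of the residuum.}
We claim that
\begin{equation}\label{resest}
|\mathcal R(v)|\lesssim K^2r^{-\theta_1}\,k\|v\|_* .
\end{equation}
We bound the five terms of (\ref{res}) in units of $k\|v\|_*$. We use $\|v\|\le\ell\|v\|_*$, $k\le K/r$, and the spatial stationarity of $\chi_j$ and $Q_j$.
\begin{itemize}
\item The first term is $O(r^{-\theta_1})$, by (\ref{aa}) and Lemma \ref{L:meyers}.
\item The second term is $O(L^{-1/2})$, because $\nabla f-g$ is supported on $\Sigma$.
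\item By (\ref{input}), the third term is $O(r^{1/4}h^{-1}(k+L^{-1/2}))=O(Kr^{-1/8})$.
\item By (\ref{input}), the fourth term is $O(\ell^{-1}r^{1/4}h^{-1})=O(r^{-5/8})$.
\end{itemize}
In the fifth term we split $w_{ij}$ into its parts on $\Sigma^+$ and outside $\Sigma^+$. The first part has norm $O(k\|\nabla v\|)$. The norm of $Q_j-Ae_j$ on $\Sigma^+$ is $O(L^{-1/2})$, so this part contributes $O(L^{-1/2})$ in our units.

The second part $w^\circ$ is the product of a shift of $v$ with a deterministic function of size $O(k^2)$. The gradient of this function is $O(k^3)$, except within distance $4$ of $\Sigma$, where it is $O(k^2)$. Hence
\[
\|w^\circ\|\lesssim kK\|v\|_*,\qquad\|w^\circ\|_*\lesssim k^2K\|v\|_* .
\]
By (\ref{input}), the pairing of $w^\circ$ with $\langle Q_j\rangle-Ae_j$ contributes $O(Kr^{-\theta_1})$. Its pairing with $Q_j-\langle Q_j\rangle$ contributes $O(kKr^{1/4}h^{-1})=O(K^2r^{-5/8})$. Since $\theta_1\le\frac18$, this proves (\ref{resest}).

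\medskip

{\sc Step 5. Conclusion.}
The process $v:=\widetilde W-W$ takes values in $\X$, and is stationary and $C^1$ in time. By (\ref{W}) and (\ref{energy}), $\|v\|_*^2\lesssim\mathcal R(v)$. So (\ref{resest}) gives
\[
\|v\|\le\ell\|v\|_*\lesssim K^3r^{-\theta_1}.
\]
Since $\langle\chi_j\rangle=0$, we have $(f,\widetilde W)=\|f\|^2=1$. Thus $|(f,W)-1|\lesssim K^3r^{-\theta_1}$ for all small $s$. As $K=1+\ell|q|$, the proposition follows from (\ref{resp}). \qed

\appendix

\section{The Gaussian determinant on a torus}
For the standard Laplacian, the following asymptotics are due to \cite{DD} for $d=2$ and to \cite{CJK} in general. We include a proof because we need a general matrix $A$ and uniformity in the aspect ratios.

\begin{lemma}\label{L:gauss}
For symmetric $A$ with $\lambda\le A\le\lambda^{-1}$ we have, in the periodic case,
\[
\sum_{q\in\mathcal Q\setminus\{0\}}\log\alpha(q)=N\int_{[-\pi,\pi]^d}\log\alpha\,\frac{dq}{(2\pi)^d}+\log\detz(A,\bL)+O(NL^{-d-2}).
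\]
\end{lemma}

\begin{proof}
Let $\bar\alpha(q):=q\cdot Aq$, $\Lambda:=\prod_iL_i\Z$ and $\mathcal E(s):=\int_1^\infty e^{-ts}\frac{dt}t$. The function $\mathcal E(s)+\log s$ is entire, with value $-\gamma_E$ at $s=0$, where $\gamma_E$ is Euler's constant. Consider the periodic function
\[
F(q):=\log\alpha(q)+\sum_{k\in\Z^d}\mathcal E(\bar\alpha(q+2\pi k)).
\]
It is smooth away from $2\pi\Z^d$. Near the origin it differs from $\log(\alpha/\bar\alpha)$ by a smooth function. Since $\alpha$ is even and analytic, with quadratic part $\bar\alpha$, the $n$-th derivatives of $\log(\alpha/\bar\alpha)$ are $O(|q|^{2-n})$. A dyadic decomposition then shows that the Fourier coefficient of $F$ at $x\in\Z^d$ is $O(|x|^{-d-2})$.

By Poisson summation, $\sum_{q\in\mathcal Q}F(q)$ equals $N$ times the mean of $F$, up to an error $O(N\sum_{x\in\Lambda\setminus\{0\}}|x|^{-d-2})=O(NL^{-d-2})$. Written out, this says
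\begin{equation}\label{ewald}
\sum_{q\in\mathcal Q\setminus\{0\}}\log\alpha-N\int_{[-\pi,\pi]^d}\log\alpha\,\frac{dq}{(2\pi)^d}
=\gamma_E-\sum_{q\in\Lambda^*\setminus\{0\}}\mathcal E(\bar\alpha(q))+\frac2dN\,\Gamma_1(0)+O(NL^{-d-2}).
\end{equation}
Here $\Gamma_t$ is the heat kernel of $\nabla\cdot A\nabla$ on $\R^d$, and we used
\[
\int_{\R^d}\mathcal E(\bar\alpha)\frac{dq}{(2\pi)^d}=\int_1^\infty\Gamma_t(0)\frac{dt}t=\frac2d\Gamma_1(0).
\]

On the other hand, we split the Mellin representation of $\zeta$ at $t=1$ and apply Poisson summation for $t<1$. This gives
\[
\zeta(s)\int_0^\infty t^{s-1}e^{-t}dt=\int_1^\infty t^{s-1}\sum_{q\in\Lambda^*\setminus\{0\}}e^{-t\bar\alpha(q)}dt+\frac{N\Gamma_1(0)}{s-\frac d2}-\frac1s+N\int_0^1t^{s-1}\sum_{x\in\Lambda\setminus\{0\}}\Gamma_t(x)\,dt .
\]
The reciprocal of Euler's integral on the left is $s+\gamma_Es^2+O(s^3)$. At $s=0$ the last term on the right is $O(Ne^{-cL^2})$. Hence $\zeta(0)=-1$, and $-\zeta'(0)$ agrees with the right-hand side of (\ref{ewald}) up to $O(NL^{-d-2})$.
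\end{proof}

\end{document}
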